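\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{prop}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathcal{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\SL}[2]{\mathrm{SL}_{#1}(#2)}
\newcommand{\EL}[2]{\mathrm{EL}_{#1}(#2)}
\newcommand{\Cr}{C^*_r}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\title[$C^*$-rigidity of universal lattices]{Rigidity of the reduced $C^*$-algebra of the universal lattice $\SL{3}{\ZZ[x_1,\ldots,x_k]}$}
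\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a finite index subgroup of $\SL{3}{\ZZ[x_1,\ldots,x_k]}$. We show that a torsion-free group with the same reduced $C^*$-algebra as $\Gamma$ is isomorphic to $\Gamma$. Torsion may be allowed if its centralizers have the Haagerup property, and it follows that the reduced $C^*$-algebra of the universal lattice determines $k$. The proof rests on a noncommutative cocycle superrigidity theorem in which the target group need not be discrete.
\end{abstract}

\maketitle

\section{Introduction}

Let $\R=\ZZ[x_1,\ldots,x_k]$ with $k\ge0$. The \emph{universal lattice} $\SL3\R$ coincides with the group $\EL3\R$ generated by the elementary matrices $e_{ij}(r)$ \cite{suslin}. Despite its name, it does not come with an ambient locally compact group once $k\ge1$.

Lavi and Levit \cite{LL} classified the characters of $\EL d\R$ for $d$ above the stable range, extending Bekka's theorem on $\SL d\ZZ$ \cite{bekka}. This subject grew out of Connes' proposal that the superrigidity theorems of Margulis and Zimmer should have analogues for operator algebras. A classification of characters describes the ways in which a given group can generate a tracial operator algebra. We study the opposite question: \emph{which other groups generate the same algebra?}

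\subsection*{Main results}
The regular character of a countable group $\Gamma$ gives rise to the reduced $C^*$-algebra $\Cr(\Gamma)$ and to the von Neumann algebra $L\Gamma$. We write $u_\gamma$ and $v_\lambda$ for the canonical unitaries of groups $\Gamma$ and $\Lambda$.

\begin{theorem}\label{thm:main}
Let $\Gamma\le\SL3\R$ be a subgroup containing $e_{ij}(m\R)$ for some integer $m\ge1$ and all $i\ne j$. Let $\Lambda$ be a countable group which is torsion-free or, more generally, in which the centralizer of every non-trivial torsion element has the Haagerup property. Then for every $*$-isomorphism $\theta:\Cr(\Gamma)\to\Cr(\Lambda)$ there are a group isomorphism $\delta:\Gamma\to\Lambda$, a homomorphism $\omega:\Gamma\to\TT$ and a unitary $w\in L\Lambda$ such that
$$\theta(u_\gamma)=\omega(\gamma)\,w\,v_{\delta(\gamma)}\,w^*\quad\forall\gamma\in\Gamma.$$
\end{theorem}

The assumption on $\Gamma$ holds for every finite index subgroup of $\SL3\R$. The group $\Lambda$ is not assumed to be linear or finitely generated. Every subgroup of $\SL3\R$ may serve as $\Lambda$, which gives the following.

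\begin{cor}\label{cor:main}
The algebras $\Cr(\SL3{\ZZ[x_1,\ldots,x_k]})$ for $k\ge0$ are pairwise non-isomorphic. Every automorphism of one of them is induced by a group automorphism, up to conjugation by a unitary of the group von Neumann algebra.
\end{cor}

\subsection*{Noncommutative cocycles}
Evaluation at a point $z\in\RR^k$ maps $\Gamma$ to $\SL3\RR$, and for $k\ge1$ the image is usually dense. We will use all of these maps together. This calls for a superrigidity theorem that does not assume discreteness.

Let $(Q,\tau)$ be a tracial von Neumann algebra with separable predual, $\Sigma$ a countable group and $\Gamma_0\le\SL3\RR$ a lattice. We regard a homomorphism
$$\Theta:\Gamma_0\to\mathcal U(Q\otimes_{\min}\Cr(\Sigma))$$
as a noncommutative cocycle with values in $\Sigma$. If $\Theta(\gamma)=\sum_s q_s\otimes u_s$ then its \emph{law} is the probability measure $\nu_\gamma(s)=\|q_s\|_2^2$ on $\Sigma$. The group $\Gamma_0\times\Sigma$ acts on $\M_0=Q\vt\BB(\ell^2\Sigma)$ by conjugation, via $\Theta$ and via the right regular representation.

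\begin{theorem}\label{thm:cocycle}
Assume that $\Theta(\Gamma_0)'\cap(Q\vt L\Sigma)=\CC$. Let $\sigma:\Sigma\to\SL3\RR$ be any homomorphism for which the family $(\sigma_*\nu_\gamma)_{\gamma\in\Gamma_0}$ is not tight. Then there is a projection-valued measure $F_\sigma$ on $\SL3\RR$ with values in $\M_0$ such that
$$(\gamma,s)\cdot F_\sigma(A)=F_\sigma\big(\sigma(s)\,A\,\iota(\gamma)^{-1}\big)\quad\forall\gamma\in\Gamma_0,\ s\in\Sigma,$$
where $\iota$ is the identity or the inverse transpose. The measures $F_{\sigma_1}$ and $F_{\sigma_2}$ attached to any two such homomorphisms commute.
\end{theorem}

This is the analogue of Zimmer's conclusion that a cocycle is cohomologous to the homomorphism $\iota$ \cite{zimmer}. The last assertion has no content for ordinary cocycles. Here it is what allows us to combine the different points $z$.

\subsection*{Related work}
Connes conjectured that an icc Kazhdan group is determined by its von Neumann algebra. The first groups determined in this way were found in \cite{IPV}, and the first Kazhdan ones in \cite{CIOS}. The general conjecture is false, see \cite{zhou}. Recent preprints of OpenAI \cite{OAI1,OAI2} prove it for icc groups commensurable with Kazhdan lattices over local fields of characteristic zero. These cover the case $k=0$ of Theorem \ref{thm:main} in a stronger form. Our contribution is the case $k\ge1$, and we do not use those preprints.

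Other groups determined by their reduced $C^*$-algebras appear in \cite{ER,CI}. Torsion-freeness alone does not suffice, as the free group of infinite rank shows \cite{CHS}.

\subsection*{Further questions}
Theorem \ref{thm:main} falls short of Connes' conjecture for universal lattices in three respects.
\begin{enumerate}
\item It concerns $\Cr(\Gamma)$ and not $L\Gamma$. The norm topology is needed only for Lemma \ref{lem:slow}.
\item It restricts the torsion of $\Lambda$. This is needed only for Lemma \ref{lem:ergodic}.
\item It deals with $d=3$. We use the geometry of the projective plane throughout.
\end{enumerate}
We do not know how to remove these restrictions.

\subsection*{Synopsis}
In \S\ref{sec:induced} we induce the cocycle to $\SL3\RR$. We show in \S\ref{sec:singular} that along a singular flow its singular values are nearly deterministic, with a single large gap. This leads in \S\ref{sec:boundary} to a projection-valued measure $E_p$ on the projective plane for each point $p$ of the plane. The main difficulty is that these measures have no obvious reason to commute. We show that they respect incidence in \S\ref{sec:incidence}, and that their lifts to vectors respect the pairing and the cross product in \S\ref{sec:invariants}. Commutativity and Theorem \ref{thm:cocycle} follow in \S\ref{sec:commute}. Theorem \ref{thm:main} is proved in \S\ref{sec:rigidity}.

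\subsection*{Scientific acknowledgements}
The comultiplication is used as in Ioana--Popa--Vaes \cite{IPV}. The comparison of two of its legs is modelled on Furman's method \cite{furman}, and the actions involved are von Neumann couplings in the sense of \cite{IPR}. The first step of \S\ref{sec:singular} adapts Ozawa's solidity argument \cite{ozawa}, see also \cite{BIP}. Lemma \ref{lem:triple} is a continuous form of an argument of Schmidt \cite{schmidt} on quantum symmetries of graphs without $4$-cycles. The idea of recovering discreteness from infinitely many archimedean embeddings is due to Guentner--Higson--Weinberger \cite{GHW}.

\section{The induced algebra}\label{sec:induced}

Let $\Theta$ and $\sigma$ be as in Theorem \ref{thm:cocycle}. They are fixed until the end of \S\ref{sec:commute}. We write $G=\SL3\RR$ for the group containing $\Gamma_0$ and $H=\SL3\RR$ for the target of $\sigma$.

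\subsection*{Induction}
Consider the von Neumann algebra
$$\M=\{T\in L^\infty(G\times H)\vt\M_0\;:\;T(g\gamma,h\sigma(s))=(\gamma,s)^{-1}\cdot T(g,h)\}.$$
Left translation gives commuting actions $\alpha$ of $G$ and $\beta$ of $H$ on $\M$. Put $N=\M^H$. Restriction to a Borel fundamental domain $\mathcal F$ for $G/\Gamma_0$ identifies
$$\M=L^\infty(\mathcal F)\vt Q\vt(L^\infty(H)\rtimes\Sigma)\quad\text{and}\quad N=L^\infty(\mathcal F)\vt Q\vt L\Sigma,$$
see \cite[\S X.1]{takesaki}. The copy of $L^\infty(H)$ is given on $\mathcal F\times H$ by $P(f)(g,h)=\sum_sf(h\sigma(s)^{-1})p_s$, where the $p_s$ are the minimal projections of $\ell^\infty(\Sigma)$. It satisfies $u_sP(f)u_s^*=P(\rho(\sigma(s))f)$, where $\rho$ is right translation.

Let $\tau$ be the tracial state of $N$. The semifinite trace $\Tr=\tau\circ\int_H\beta_h\,dh$ on $\M$ is invariant under both actions. Put $\HH=L^2(\M,\Tr)$. The map $f\otimes Y\mapsto P(f)Y$ identifies $L^2(H)\otimes L^2(N)$ with $\HH$.

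We have $\alpha_g=\Ad(w_g)\circ\lambda_g$, where $\lambda$ is the translation action on $L^\infty(\mathcal F)$ and $w_{gg'}=w_g\lambda_g(w_{g'})$. Each $w_g$ is a function $\mathcal F\to\Theta(\Gamma_0)$, and the measure of $\{w_g\neq1\}$ tends to $0$ as $g\to e$. Denote $P_g=\alpha_g\circ P$. Write $w_g=\sum_sb_su_s$ and let $\mu_g$ be the image under $\sigma$ of the probability measure $s\mapsto\|b_s\|_2^2$. Then $\mu_{g^{-1}}$ is the image of $\mu_g$ under inversion, and
\begin{equation}\label{eq:tv}
\sup_g\|\mu_{cgc'}-\mu_g\|\to0\quad\text{as }c,c'\to e.
\end{equation}

\subsection*{Ergodicity}
Let $d_t=\mathrm{diag}(e^{2t},e^{-t},e^{-t})$. Let $S\cong\SL2\RR$ be the lower right block of $G$, and let $V=e_{12}(\RR)e_{13}(\RR)$. A unitary representation of $G$ without non-zero invariant vectors has the following properties \cite[Chapter V]{HT}. Its coefficients vanish at infinity (the Howe--Moore theorem). The coefficients of its $\mathrm{SO}(3)$-fixed unit vectors are $O(e^{-ct})$ along $d_t$, with absolute constants. Its restriction to $S$ has no almost invariant vectors.

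The assumption on $\Theta$ says that $N^G=\CC$. Therefore \emph{an element of $\M$ fixed by $H$ and by an unbounded subgroup of $G$ is a scalar}. The same holds in the extended positive part of $\M$, by taking spectral projections. We refer to this fact as \emph{ergodicity}.

\subsection*{Observables}
An \emph{observable} on a locally compact second countable space is a positive $\M$-valued Borel measure $\Phi$ of total mass $1$. We write $\Phi(f)=\int f\,d\Phi$. It is \emph{sharp} if it is projection-valued. An observable on an $H$-space is \emph{covariant} if $\beta_h\Phi(A)=\Phi(hA)$. For example, each $P_g$ is sharp and covariant.

A smooth compactly supported function $k(y,y')$ can be written as $\sum f_i(y)f'_i(y')$ with $\sum\|f_i\|_\infty\|f'_i\|_\infty<\infty$. Given two observables $\Phi,\Phi'$ and an operator $T$ we put
$$k\odot T=\sum_i\Phi(f_i)\,T\,\Phi'(f_i')\quad\text{and}\quad[k]=k\odot1.$$
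This is independent of the expansion. It is multiplicative in $k$ if the observables are sharp. The observables in question will be clear from the variables.

\begin{lemma}\label{lem:transport}
Let $\Phi$ be a covariant observable, $g\in G$ and $Y\in L^2(N)$. There is a measure $\mu$ of mass $\|Y\|_2^2$ such that
\begin{equation}\label{eq:transport}
\|P_g(A)\,Y\,\Phi(B)^{1/2}\|_2^2=\int\vol\{x\in A:xy\in B\}\,d\mu(y).
\end{equation}
\end{lemma}
\begin{proof}
Left multiplication by $P_g$ commutes with right multiplication by $\Phi$. So the left side defines a measure on the product space. It is $H$-invariant, and its first marginal is $\|Y\|_2^2\vol$. It is therefore a product measure in the coordinates $(x,x^{-1}y)$.
\end{proof}

If $A$ has infinite volume and the right side is finite, the vector on the left is defined by exhausting $A$. For $Y=1$ we call $\mu$ the \emph{law} of the pair $(P_g,\Phi)$. The law of $(P_g,P_{g'})$ is $\mu_{g^{-1}g'}$. In particular
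\begin{equation}\label{eq:state}
\|P_g(A)P(\Omega)\|_2^2=\int_\Omega\mu_g(x^{-1}A)\,dx.
\end{equation}
Strong convergence of a bounded net in $\M$ can be tested on the vectors $P(\Omega)$ with $\Omega$ compact.

Suppose that $\Phi$ is sharp and $f$ is a bounded Borel function. Let $f(x^{-1}y)$ act on $\HH$, via $P_g$ on the left and $\Phi$ on the right. This operator commutes with $\beta$ and with $P_g$, so it takes $P_g(A)$ to $P_g(A)Y$ for a unique $Y\in L^2(N)$. We say that $Y$ \emph{represents} $f(x^{-1}y)$. Note that $\tau(Y)$ is the integral of $f$ against the law of $(P_g,\Phi)$.

\begin{lemma}\label{lem:noinv}
There are no non-zero $G$-invariant vectors in $\HH$. Consequently $\mu_g\to0$ on compact sets as $g\to\infty$.
\end{lemma}
\begin{proof}
Assume otherwise. By ergodicity, the vectors $\zeta T$ with $\zeta$ invariant and $T\in\M$ span a dense subspace. Such a $\zeta$ commutes with $\Theta(\Gamma_0)$, so that
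$$\|\Theta(\gamma)P(A)\Theta(\gamma)^*\zeta T\|_2\le\|P(A)\zeta\|_2\|T\|.$$
Take $A$ to be the complement of a large compact set. The analogue of \eqref{eq:state} for $\Theta(\gamma)$ shows that $(\sigma_*\nu_\gamma)$ is tight, a contradiction. The second statement follows from \eqref{eq:state} and the Howe--Moore theorem.
\end{proof}

\section{Singular values}\label{sec:singular}

Let $x\in H$ have singular values $s_1\ge s_2\ge s_3$. Its \emph{gaps} are $\kappa_i(x)=\log(s_i/s_{i+1})$. Let $\PP$ and $\PP^*$ be the spaces of points and of lines of the real projective plane. Lines are represented by covectors. Let $x^+\in\PP$ be a top eigendirection of $xx^{\mathsf T}$, chosen in a Borel manner, and let $x^-=(x^{-\mathsf T})^+\in\PP^*$. For fixed $c,c'\in H$ the distance between $(cxc')^+$ and $cx^+$ tends to $0$ as $\kappa_1(x)\to\infty$. The same is true of $x^-$ and $\kappa_2$.

For a bounded function $f:H\to\CC$ define $m_f$ on $L^2(N)$ by $m_f(bu_s)=f(\sigma(s))bu_s$, where $b\in L^\infty(\mathcal F)\vt Q$. For a bounded function $f:H\to L^2(H)$ define $m_f:L^2(N)\to\HH$ by $m_f(bu_s)=P(f(\sigma(s)))bu_s$. We let $\rho$ act trivially on $\CC$.

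\begin{lemma}\label{lem:slow}
Let $f_n$ be Borel maps from $H$ to the unit ball of $\CC$ or of $L^2(H)$ with
$$\sup_x\|f_n(cxc')-\rho(c)f_n(x)\|\to0\quad\forall c,c'\in H.$$
Then the vectors $m_{f_n}(w_{d_t})w_{d_t}^*$ are asymptotically $S$-invariant, uniformly in $t$ and on compact subsets of $S$. In the scalar case $P_{gc}(f_n)-P_g(f_n)\to0$ strongly for each $c\in G$, uniformly in $g$.
\end{lemma}
\begin{proof}
The commutator of $m_{f_n}$ with left or right multiplication by $q\otimes u_s$ tends to $0$ in operator norm. The same is then true for every element of $Q\otimes_{\min}\Cr(\Sigma)$, and in particular for each $\Theta(\gamma)$. For $c$ in a compact set, the function $w_c$ takes values in a fixed finite set outside a small subset of $\mathcal F$. The operator $m=m_{f_n}$ is decomposable over $\mathcal F$ and commutes with $\lambda$. For $c\in S$ and $d=d_t$ we obtain
\begin{align*}
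\alpha_c(m(w_d)w_d^*)&=w_c\,m(\lambda_cw_d)\,w_{cd}^*\approx m(w_{cd})\,w_{cd}^*\\
&=m(w_d\lambda_d(w_c))\,\lambda_d(w_c)^*w_d^*\approx m(w_d)w_d^*.
\end{align*}
Likewise $\|[\Theta(\gamma),P(f_n)]\|\to0$. So $P_c(f_n)-P(f_n)$ has small norm outside a small subset of $\mathcal F$, and this property is preserved by $\alpha_g$.
\end{proof}

Let $L(t)$ be a median of $\log\|x\|$ with respect to $\mu_{d_t}$.

\begin{prop}\label{prop:singular}
Up to replacing $\sigma$ by its inverse transpose, the distributions of $\kappa_2(x)$ and of $\log\|x\|-L(t)$ under $\mu_{d_t}$ are tight for $t\ge0$. Moreover $\liminf_{t\to\infty}L(t)/t>0$.
\end{prop}
\begin{proof}
The action of $H$ on its flag manifold is topologically amenable. So there are continuous maps $\zeta_n$ from the flag manifold to the unit sphere of $L^2(H)$ with $\sup_y\|\zeta_n(cy)-\rho(c)\zeta_n(y)\|\to0$ for all $c$. Let $\psi:\RR\to[0,1]$ be Lipschitz, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. If $L_n$ grows fast enough then Lemma \ref{lem:slow} applies to
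$$f_n(x)=\psi\big(\min(\kappa_1,\kappa_2)(x)/L_n\big)\,\zeta_n(x^+,x^-).$$
As $S$ has no almost invariant vectors in $\HH$ we get $\sup_t\int\|f_n\|^2d\mu_{d_t}\to0$. Hence $\min(\kappa_1,\kappa_2)$ is tight.

Next apply Lemma \ref{lem:slow} to $f_n(x)=\|x\|^{is_n}$ for any sequence $s_n\to0$. The resulting unit vectors of $L^2(N)$ must be close to scalars. This means that $|\int\|x\|^{is}d\mu_{d_t}|\to1$ as $s\to0$, uniformly in $t$. Hence $\log\|x\|$ is tight around its median. The same holds for $\log\|x^{-1}\|$.

Thus $(\kappa_1,\kappa_2)$ is tight around a deterministic path. This path stays near the union of the two axes. It tends to infinity by Lemma \ref{lem:noinv}, and it has bounded increments by \eqref{eq:tv}. So it stays near one axis for $t\ge0$. The inverse transpose exchanges the two axes.

Finally let $\xi=P(\{\|x\|\le2e^{L(t)}\})$, so that $\|\xi\|_2^2=O(e^{CL(t)})$. The numbers $\langle\alpha_{cd_tc'}\xi,\xi\rangle$ are non-negative, and for $c,c'$ near $e$ they are bounded away from $0$ by \eqref{eq:tv} and \eqref{eq:state}. Averaging over $c,c'\in\mathrm{SO}(3)$ shows that $e^{CL(t)-c_0t}$ is bounded away from $0$ for some $c_0>0$.
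\end{proof}

From now on we normalize $\sigma$ as in Proposition \ref{prop:singular}. Applying the inverse transpose to both $G$ and $H$ preserves this normalization and exchanges points with lines. Every statement below therefore has a \emph{dual}, which we use freely.

\section{Boundary observables}\label{sec:boundary}

Let $T_t(f)=P_{d_t}(f(x^+))$ for a bounded Borel function $f$ on $\PP$.

\subsection*{Points}

\begin{prop}\label{prop:limit}
There is a sharp covariant observable $E$ on $\PP$ such that $T_t(f)\to E(f)$ strongly as $t\to\infty$ for every continuous $f$. It is fixed by the stabilizer of $[e_1]$ in $G$.
\end{prop}
\begin{proof}
Let $U,U'\subset\PP$ have disjoint closures. Put $A=\{\kappa_2\le C,\ \kappa_1\ge L,\ x^+\in U\}$ and define $A'$ likewise. In what follows, bounds depend only on $C,U$ and $U'$. Let $a_i(l)\in H$ be the positive diagonal matrix whose $i$-th entry is $e^l$ times the other two. Any $x\in A$ and $x'\in A'$ can be written as
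$$x=h\,a_1(l)\,b\quad\text{and}\quad x'=h\,a_2(l')\,b'$$
with $l,l'\ge L$ and with $h,b,b'$ bounded. Indeed, choose $h$ taking $[e_1],[e_2]$ to $x^+,x'^+$, and note that conjugation by $a_1(l)^{-1}$ does not expand the stabilizer of $[e_1]$. So the gaps of $y=x^{-1}x'$ are $l'+O(1)$ and $l+O(1)$.

If two such pairs have the same $y$, then $h_2^{-1}x_2x_1^{-1}h_1$ is a conjugate of a bounded matrix by $a_1(l)$, and also by $a_2(l')$. The first fact bounds its rows $2,3$ and the second bounds its rows $1,3$. Therefore $\vol\{x\in A:xy\in A'\}$ is bounded. Now \eqref{eq:transport} gives
$$\|P_{d_t}(A)P_{d_{t'}}(A')\|_2^2\le O(1)\,\mu_{d_{t'-t}}\{\min(\kappa_1,\kappa_2)\ge L-O(1)\}.$$
This tends to $0$ as $L\to\infty$, uniformly in $t$ and $t'$. Let $\xi=P(\Omega)$. Since $|\langle T\xi,\xi\rangle|\le\|T\|_2\|\xi\|_2$, we deduce from \eqref{eq:state} and Proposition \ref{prop:singular} that
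$$\langle T_t(U)\xi,T_{t'}(U')\xi\rangle\to0\quad\text{as }t,t'\to\infty.$$

Partition $\PP$ into small sets $U_i$ such that each closure meets a bounded number of the others. If $f$ takes the real value $f_i$ on $U_i$ then
$$\|(T_t(f)-T_{t'}(f))\xi\|^2=\sum_{i,j}(f_i-f_j)^2\operatorname{Re}\langle T_t(U_i)\xi,T_{t'}(U_j)\xi\rangle.$$
Only neighboring pairs survive in the limit. Their contribution is small when $f$ approximates a continuous function. So the strong limit $E$ exists, and it is multiplicative and covariant.

Clearly $E$ is fixed by $d_t$. Invariance under the centralizer of $d_t$ follows from the last statement of Lemma \ref{lem:slow}, applied to $\psi(\kappa_1(x)/n)f(x^+)$. If $u\in V$ then $d_{-t}ud_t\to e$. So $P_{ud_t}$ and $P_{d_t}$ coincide outside a subset of $\mathcal F$ whose measure tends to $0$. Thus every weak limit of operators $P_{d_t}(f_t)$ with $|f_t|\le1$ is fixed by $V$.
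\end{proof}

Put $E_{g[e_1]}=\alpha_g\circ E$. For continuous $f$ the map $p\mapsto E_p(f)$ is strongly continuous. Dually we obtain observables $E_\ell$ on $\PP^*$ indexed by lines $\ell$.

\subsection*{Vectors}
Let $\mathcal S$ be the $H$-space of positive semidefinite quadratic forms of rank two on $\RR^3$. The adjugate of $q\in\mathcal S$ equals $aa^{\mathsf T}$ for a vector $a=a(q)$ spanning $\ker q$. This vector is defined up to sign and depends equivariantly on $q$. Consider the forms
$$q_t(x)=e^{-L(t)}x^{-\mathsf T}x^{-1}.$$
By Proposition \ref{prop:singular} the logarithms of their two largest eigenvalues are tight, and the smallest eigenvalue tends to $0$. Fix an ultrafilter $\mathfrak u$ on $\RR$ converging to $+\infty$. The weak limit
$$\Phi(f)=\lim_{t\to\mathfrak u}P_{d_t}(f\circ q_t)$$
is a $V$-invariant covariant observable on $\mathcal S$. It commutes with $E$, and its image under $q\mapsto\ker q$ is $E$. It need not be sharp. Let $\Phi^*$ be its dual.

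\begin{prop}\label{prop:lift}
There are sharp covariant observables $D_v$ on $(\RR^3\setminus0)/{\pm}$ for $v\in\RR^3\setminus0$, and a constant $\chi>0$, with the following properties.
\begin{enumerate}
\item The image of $D_v$ on $\PP$ is $E_{[v]}$, and $\alpha_g\circ D_v=D_{gv}$.
\item $D_{rv}$ is the image of $D_v$ under multiplication by $|r|^\chi$.
\item Put $W^v_s=D_v(|a|^{is})$. Then $\Phi(|a(q)|^{is})=c_sW_s^{e_1}$, where $c_s\in\CC$ is non-zero for small $s$.
\end{enumerate}
\end{prop}
\begin{proof}
Say that $T\in\M$ has \emph{weight $s$} if it commutes with $E$ and
$$\beta_h(T)=E\big((|h^{-1}a|/|a|)^{is}\big)\,T\quad\forall h\in H.$$
If $T,T'$ have weight $s$ then $T^*T'$ and $T'T^*$ lie in $N$. By ergodicity the $V$-invariant operators of weight $s$ are either all zero or the multiples of a single unitary. The operators $\Phi(|a(q)|^{is})$ are of this kind. They are strongly continuous in $s$ and equal to $1$ at $s=0$. Taking products gives a continuous projective representation of $\RR$, which lifts to a unitary group $W_s$. Let $D_{e_1}$ be the joint spectral measure of $E$ and $W$.

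The stabilizer of $[e_1]$ normalizes $V$. So it multiplies $W_s$ by a continuous character, necessarily of the form $|g_{11}|^{i\chi s}$. This proves everything except that $\chi>0$.

Every weak limit point of $e^{-isL(t)}P_{d_t}(\|x\|^{is})$ is a multiple of $W_s$, so $\alpha_{d_r}$ multiplies it by $e^{2i\chi rs}$. In any vector state, the distribution of $\log\|x\|-L(t)-2\chi r$ under $P_{d_{t+r}}$ thus has the same limits as that of $\log\|x\|-L(t)$ under $P_{d_t}$. By tightness, $\limsup_t|L(t+r)-L(t)-2\chi r|$ is bounded independently of $r$. Hence $L(t)/t\to2\chi$, and $\chi>0$ by Proposition \ref{prop:singular}.
\end{proof}

Dually we have $D_\varphi$ and $W_s^\varphi$ for covectors $\varphi$. We abbreviate $E_v=E_{[v]}$ and $E_\varphi=E_{\ker\varphi}$.

\begin{cor}\label{cor:span}
If $p\ne p'$ then the ranges of the operators $E_p(f)-E_{p'}(f)$ with $f$ smooth span a dense subspace of $\HH$.
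\end{cor}
\begin{proof}
By ergodicity the projection onto the closed span is $0$ or $1$. If it is $0$ then $E$ is $G$-invariant, because $G$ is $2$-transitive on $\PP$. Then $G$ acts unitarily and continuously on the operators of weight $s$, completed in the norm $\tau(T^*T)^{1/2}$. The $V$-fixed vector $W_s$ is $G$-fixed by the Howe--Moore theorem. This contradicts $\chi>0$.
\end{proof}

\section{Incidence}\label{sec:incidence}

A set of points and a set of lines are \emph{transverse} if none of the points lies on any of the lines. Let $\mathcal Y$ be the $H$-space of \emph{decorated flags}, namely pairs $(\pm a,\pm m)$ of a non-zero vector and a non-zero covector with $\langle a,m\rangle=0$.

\begin{lemma}\label{lem:count}
Let $U\subset\PP$ and $U'\subset\PP^*$ be compact.
\begin{enumerate}
\item Let $C\subset\mathcal S$ be a compact set whose kernels are transverse to $U'$. Then $\vol\{x:x^-\in U',\ xq\in C\}$ is bounded in $q\in\mathcal S$. Every $x$ in this set satisfies $\|x^{-1}\|=O(|a(q)|)$.
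\item Let $C\subset\mathcal Y$ be a compact set whose points are transverse to $U'$ and whose lines are transverse to $U$. Then $\vol\{x:x^+\in U,\ x^-\in U',\ xy\in C\}$ is bounded in $y\in\mathcal Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Transversality gives $|x^{-1}a|\ge\delta\|x^{-1}\|$ for the vectors $a$ coming from $C$. This includes the last claim of (1). After multiplying on the left by bounded elements, two solutions in (1) take the form $x$ and $nx$ with $n\in V$, and the first columns of their inverses are comparable to the norms of these inverses. The inverses have the same first column, and their other columns differ by $n_{12}$ and $n_{13}$ times that column. So $n$ is bounded.

In (2) the matrix $n$ is upper unitriangular, and in addition the common third row of $x$ and $nx$ is comparable to both norms. The second columns of the inverses bound $n_{12}$. The second and first rows then bound $n_{23}$ and $n_{13}$.
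\end{proof}

Let $F$ be a projection-valued measure on $\PP$ acting on some Hilbert space, and let $J$ be a bounded operator from $\HH$ to that space. We say that $(F,J)$ is \emph{incident with} the line $\ell$ if $F(U)JE_\ell(U')=0$ for all transverse compact sets $U$ and $U'$.

\begin{prop}\label{prop:incident}
If $p\in\ell$ then $(E_p,1)$ is incident with $\ell$.
\end{prop}
\begin{proof}
Assume that $p=[e_1]$. Let $f\in C(\PP^*)$ have support transverse to the kernels of a compact set $C\subset\mathcal S$. The operator $E_\ell(f)$ is a strong limit of operators $P_g(f(x^-))$. By \eqref{eq:transport}, Lemma \ref{lem:count} and lower semicontinuity, $E_\ell(f)\Phi(C)^{1/2}$ belongs to $\HH$. This vector is fixed by $V$, because $V$ fixes every line through $p$. It vanishes by the Howe--Moore theorem. Now let $C$ exhaust the preimage of $U$.
\end{proof}

\begin{lemma}\label{lem:triple}
Let $(F_1,J_1)$ and $(F_2,J_2)$ be incident with $\ell$.
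\begin{enumerate}
\item $\sum_iF_1(a_i)J_1E_\ell(m_i)=0$, where $a$ and $m$ are Borel unit representatives of points and of lines.
\item If $U_1,U_2\subset\PP$ are disjoint and compact and $f\in C^\infty(\PP^*)$ then
$$F_1(U_1)J_1\,E_\ell(f)\,J_2^*F_2(U_2)=f(a\wedge b)\odot\big(F_1(U_1)J_1J_2^*F_2(U_2)\big).$$
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Partition $\PP$ into sets $U$ of diameter at most $\varepsilon$, so that every line passes within $\varepsilon$ of only $O(1/\varepsilon)$ of them. Choose $a_U\in U$, and let $U^\sharp$ be the set of lines passing within $\varepsilon$ of $U$. Up to signs and an error of norm $O(\varepsilon)$, the operator in question is
$$\sum_UF_1(U)J_1E_\ell\big(\langle a_U,m\rangle1_{U^\sharp}\big).$$
The summands have orthogonal ranges. So the squared norm of its value at $\xi$ is $O(\varepsilon^2)\sum_U\|E_\ell(U^\sharp)\xi\|^2=O(\varepsilon)\|\xi\|^2$.

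(2) Call the left side $T(f)$. By subdividing we may assume that the lines meeting both $U_1$ and $U_2$ lie inside a compact box $B$ of the chart $m_3\ne0$. Incidence gives $T(f)=T(f1_B)$. By (1) the operators $T_i=T(f1_Bm_i/m_3)$ satisfy
$$\sum_ia_i\odot T_i=\sum_ib_i\odot T_i=0.$$
Cramer's rule gives $T_i=\big((a\wedge b)_i/(a\wedge b)_3\big)\odot T_3$. By induction the formula holds for polynomials in this chart. It extends to smooth functions by approximation in $C^r(B)$ with $r$ large.
\end{proof}

\begin{cor}\label{cor:incidence}
\begin{enumerate}
\item If $p\in\ell$ then $E_p$ and $E_\ell$ commute.
\item If $(F,J)$ is incident with two distinct lines through $p$ then $F(f)J=JE_p(f)$ for all $f$.
\item If $p\notin\ell$ then $(E_p,1)$ is not incident with $\ell$.
\end{enumerate}
\end{cor}
\begin{proof}
Let $U_1,U_2$ be disjoint compact sets. For (1), Lemma \ref{lem:triple} gives $E_p(U_1)E_\ell(f)E_p(U_2)=0$.

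For (2) put $T=F(U_1)JE_p(U_2)$. Then $TE_\ell(f)=f(a\wedge b)\odot T$ for both lines $\ell$. So $T=0$ by the dual of Corollary \ref{cor:span}.

If (3) fails for one pair then by transitivity every $(E_p,1)$ is incident with every line. By (2) all the $E_p$ coincide, contradicting Corollary \ref{cor:span}.
\end{proof}

\subsection*{Full flags}
Let $g_t=\mathrm{diag}(e^t,1,e^{-t})$.

\begin{prop}\label{prop:regular}
For continuous $f$ we have $P_{g_t}(f(x^+))\to E_{e_1}(f)$ and $P_{g_t}(f(x^-))\to E_{e_3^*}(f)$ strongly as $t\to\infty$.
\end{prop}
\begin{proof}
By duality it suffices to prove the second statement. Let $v$ be $e_2$ or $e_1+e_2$, and let $\Phi'=\alpha_g\circ\Phi$ where $ge_1=v$. By Proposition \ref{prop:lift}, the distribution of $a(q)$ under the law of $(P_{g_t},\Phi')$ depends only on $g_t^{-1}v$. This vector stays in a compact subset of $\RR^3\setminus0$, so these distributions are tight. Let $U'$ and $C$ be as in Lemma \ref{lem:count}(1). Then \eqref{eq:transport} gives
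$$\sup_{t\ge0}\big\|P_{g_t}(\{x^-\in U',\ \|x^{-1}\|\ge L\})\,\Phi'(C)^{1/2}\big\|_2\to0\quad\text{as }L\to\infty.$$
On the other hand $P_{g_t}(\{\|x^{-1}\|\le L\})\to0$ strongly. Hence $P_{g_t}(\{x^-\in U'\})E_v(U)\to0$ strongly for transverse compact sets $U$ and $U'$.

The operators $P_{g_t}(f(x^-))$ define a representation $F$ of $C(\PP^*)$ on any ultrapower of $\HH$. Let $J$ be the diagonal embedding. We have shown that $(F,J)$ is incident, in the dual sense, with two points of the line $\ker e_3^*$. The dual of Corollary \ref{cor:incidence}(2) completes the proof.
\end{proof}

For a flag $c=(p,\ell)$ let $E_c$ be the joint spectral measure of $E_p$ and $E_\ell$. It is carried by the flag manifold.

\begin{prop}\label{prop:opposite}
Let $c$ and $c'$ be opposite flags. Then $E_c(U)E_{c'}(U')\ne0$ for some compact sets $U,U'$ of mutually opposite flags.
\end{prop}
\begin{proof}
Write $c=(p,\ell)$ and $c'=(p',\ell')$. By Corollary \ref{cor:incidence}(3) there are transverse compact sets with $T=E_\ell(B)E_{p'}(B')\ne0$. If the proposition fails then it fails for all opposite pairs. In that case $(E_p,T)$ is incident with every line through $p'$ that misses $p$, so $T$ intertwines $E_{p'}$ with $E_p$. Then $T=E_p(B')T=0$ by Proposition \ref{prop:incident}, a contradiction.
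\end{proof}

\section{The pairing and the cross product}\label{sec:invariants}

We show that the observables $D_v$ and $D_\varphi$ respect the two basic operations of three-dimensional linear algebra, up to sign. Inside square brackets, the letters $a,b,m$ stand for unit representatives.

\begin{lemma}\label{lem:mixing}
Let $\varphi$ be a covector and $\Psi$ a $G$-translate of $\Phi^*$ lying over $E_\varphi$. Let $k\in C(\PP)$, and let $C$ be a compact set whose lines are transverse to $\supp k$. For every $Y\in L^2(N)$ the vectors
$$\xi_t=T_t(k)\,\alpha_{d_t}(Y)\,\Psi(C)^{1/2}$$
are bounded in $\HH$ and converge weakly to $\tau(Y)E_{e_1}(k)\Psi(C)^{1/2}$.
\end{lemma}
\begin{proof}
We have $\|\xi_t\|_2=O(\|Y\|_2)$ by \eqref{eq:transport} and the dual of Lemma \ref{lem:count}(1). So we may assume that $Y\in N$. Then $\alpha_{d_t}(Y)\to\tau(Y)$ weakly by the Howe--Moore theorem, while $T_t(k)^*$ converges strongly.
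\end{proof}

\begin{prop}\label{prop:pairing}
After rescaling all the $D_\varphi$ by one constant the following holds. If $\langle v,\varphi\rangle=1$ then $D_v(U)D_\varphi(U')=0$ for all compact sets such that $|\langle a,m\rangle|\notin\{0,1\}$ on $U\times U'$.
\end{prop}
\begin{proof}
We may assume that $v=e_1$ and $\varphi=e_1^*$. Let $Y$ represent $|x^{\mathsf T}m|^{is}$ for the pair $(P,D_\varphi)$. As $d_t$ rescales $\varphi$, the element $\alpha_{d_t}(Y)$ represents the same function for $(P_{d_t},D_\varphi)$ up to a phase. Let $k,k'$ be smooth with transverse supports, and with $k'=1$ on the lines of $C$. Up to a phase,
$$\xi_t=T_t(k)\,P_{d_t}(\|x\|^{is})\,\big[(|x^{\mathsf T}m|/\|x\|)^{is}k'(m)\big]\,W_s^\varphi\,\Psi(C)^{1/2}.$$
By transversality, the kernel is a smooth function of $m$ and $xx^{\mathsf T}/\|x\|^2$ near the relevant compact set. Pass to the limit along $\mathfrak u$, and then enlarge $C$. Proposition \ref{prop:lift}(3) and Lemma \ref{lem:mixing} give constants $\theta_s$ for small $s$ such that
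$$W_s^v\,\big[k(a)k'(m)|\langle a,m\rangle|^{is}\big]\,W_s^\varphi=\theta_s\,E_v(k)E_\varphi(k')$$
for all smooth $k,k'$ with transverse supports. So the function $|\langle a,m\rangle|^{is}-\theta_s$ of two unnormalized vectors annihilates $D_v(U)D_\varphi(U')$ whenever $\langle a,m\rangle\neq0$ on $U\times U'$. We may divide by this function near any point where it does not vanish. It vanishes for all small $s$ at no more than one value of $|\langle a,m\rangle|$, and we rescale this value to $1$.
\end{proof}

\begin{prop}\label{prop:cross}
If $\langle w,\varphi\rangle=0$ then $D_w$ and $D_\varphi$ commute, and so define a sharp observable $D_{w,\varphi}$ on $\mathcal Y$. There is a constant $\kappa>0$ with the following property. If $\varphi=w\wedge w'$ then $D_{w,\varphi}(U)D_{w',\varphi}(U')=0$ for all compact sets such that $U\times U'$ contains no pair $((a,m),(b,m))$ with $a\wedge b\in\{0,\pm\kappa m\}$.
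\end{prop}
\begin{proof}
We may assume that $w=e_1$, $w'=e_2$ and $\varphi=e_3^*$. Fix a small $s$.

\emph{Step 1: an auxiliary operator.} Let $\Phi=J^*F(\cdot)J$ be a dilation of $\Phi$ to a projection-valued measure. Since $E_w$ is sharp, the isometry $J$ intertwines $E_w$ with the image of $F$ on $\PP$. Choose a smooth positive function $n(q,m)$ on $\mathcal S\times\PP^*$ such that
$$q(b)^{1/2}=n(q,m)\,|a\wedge b|$$
whenever $a$ is a unit vector in $\ker q$ and both $a$ and $b$ lie on the line $m$. For $f\in C_c^\infty(\mathcal S)$ with $0\le f\le1$ put
$$S_f=\big(f(q)\,n(q,m)^{is}\big)\odot J,$$
using $F$ on the left and $E_\varphi$ on the right. Then $S_f^*S_f\in\M$, and it increases with $f$.

We claim that $\sup_fW^\varphi_{-s}S_f^*S_fW^\varphi_s$ is $H$-invariant. If $\ker q=[a]$ lies on $m$ then
$$n(h^{-1}q,h^{-1}m)=n(q,m)\,\frac{|h^{-1}a|}{|a|}\,\frac{|m|}{|h^{\mathsf T}m|}.$$
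A smooth kernel vanishing on the incident pairs is locally a multiple of $\langle a,m\rangle$, so it annihilates $J$ by Lemma \ref{lem:triple}(1). We may therefore use the displayed formula everywhere. Its last factor cancels against the transformation rule of $W_s^\varphi$. Its middle factor contributes a unitary on the left. This proves the claim.

The supremum is also fixed by $X=e_{13}(\RR)$, which fixes $\Phi$ and $D_\varphi$. By ergodicity it is a constant in $[0,\infty]$.

\emph{Step 2: the constant is finite.} Let $Y$ represent $|x^{-1}b|^{is}$ for the pair $(P,D_{w'})$. Note that $\tau(Y)\neq0$ as $s$ is small. Let $\varphi'$ be any line through $[w']$ that misses $[w]$. Apply Lemma \ref{lem:mixing} to $\varphi'$, to this $Y$ and to a smooth $k$. Let $k'$ be smooth, supported away from $\supp k$, and equal to $1$ on all the points of the lines of $C$. Then $E_{w'}(k')\Psi(C)^{1/2}=\Psi(C)^{1/2}$ by Proposition \ref{prop:incident}. Extend $f$ to a neighborhood of $\mathcal S$. Up to a phase,
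$$P_{d_t}(f\circ q_t)\,\xi_t=\big[f(q_t(x))\,k(x^+)\,q_t(x)(b)^{is/2}\,k'(b)\big]\,W_s^{w'}\,\Psi(C)^{1/2}.$$
Let $\zeta\in\M\cap\HH$ and consider the vector
$$\eta=\big[k(a)k'(b)|a\wedge b|^{is}\big]\,W_s^{w'}\,\Psi(C)^{1/2}\zeta,$$
where the bracket refers to $E_w$ and $E_{w'}$. By Lemma \ref{lem:triple}(2) we may substitute $a\wedge b$ for $m$ when computing $S_f\eta$. Thus
$$S_f\eta=\Big(\big(f(q)\,k(\ker q)\,q(b)^{is/2}\,k'(b)\big)\odot J\Big)\,W_s^{w'}\,\Psi(C)^{1/2}\zeta.$$
Expand the kernel and use the definition of $\Phi$. We find that along $\mathfrak u$ the vectors $P_{d_t}(f\circ q_t)\xi_t\zeta$ have norms tending to $\|S_f\eta\|$, and that they converge weakly to $J^*S_f\eta$ up to a phase. In particular $\sup_f\|S_f\eta\|<\infty$.

The vectors $\xi_t\zeta$ are bounded and $\Phi(f)\to1$ as $f\uparrow1$. So the same computation gives
\begin{equation}\label{eq:Z}
\lim_{f\uparrow1}J^*S_f\eta=\theta\,E_w(k)\Psi(C)^{1/2}\zeta
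\end{equation}
weakly, where $\theta$ depends only on $s$ and $|\theta|=|\tau(Y)|$. By Corollary \ref{cor:incidence}(3) the right side is non-zero for some choice of $k,C$ and $\zeta$. For this choice $\eta\ne0$. So the constant of Step 1 is finite.

\emph{Step 3: the identity.} The bounded operator $Z=\lim_fJ^*S_f\in\M$ now exists. It is non-zero and commutes with $E_w$. By the computation of Step 1 the operator $W^w_{-s}ZW^\varphi_s$ is fixed by $H$ and by $X$. So $Z$ is a non-zero multiple of $W_s^wW^\varphi_{-s}$. In particular $D_\varphi$ commutes with $E_w$. Dually, $D_w$ commutes with $E_\varphi$.

We claim that for a constant $\theta_s\neq0$ and all smooth $k,k'$ with disjoint supports,
\begin{equation}\label{eq:cross}
W^w_sW^\varphi_{-s}\,\big[k(a)k'(b)|a\wedge b|^{is}\big]\,W_s^{w'}=\theta_s\,E_w(k)E_{w'}(k').
\end{equation}
Let $T$ be the difference of the two sides, with the constant provided by \eqref{eq:Z}. Since $E_{\varphi'}$ commutes with $E_{w'}$, equation \eqref{eq:Z} says that $(E_w,T)$ is incident with $\varphi'$. This holds for more than one line $\varphi'$. By Corollary \ref{cor:incidence}(2) the operator $T$ intertwines $E_{w'}$ with $E_w$. It vanishes because the supports are disjoint.

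\emph{Step 4: conclusion.} The operator $W_r^\varphi W_s^wW^\varphi_{-r}$ has weight $s$ and is fixed by $X$. By ergodicity it equals $e^{i\omega rs}W^w_s$ for a constant $\omega$. The same constant serves for $w'$, as $G$ is transitive on incident pairs. Conjugation by $W_r^\varphi$ multiplies the left side of \eqref{eq:cross} by $e^{2i\omega rs}$ and fixes the right side. The right side is not always zero since $E_w\ne E_{w'}$. So $\omega=0$, and $D_w$ commutes with $D_\varphi$.

Now \eqref{eq:cross} says that $(|a\wedge b|/|m|)^{is}-\theta_s$ annihilates $D_{w,\varphi}(U)D_{w',\varphi}(U')$ whenever $a\wedge b\ne0$ on $U\times U'$. We conclude as in Proposition \ref{prop:pairing}.
\end{proof}

\section{Cocycle superrigidity}\label{sec:commute}

\subsection*{Commutativity}
The two invariants of \S\ref{sec:invariants} force a root subgroup of $G$ to act as a root subgroup of $H$, up to a sign. We show that this rules out noncommutativity.

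\begin{prop}\label{prop:commute}
The observables $E_p$ for $p\in\PP$ commute with each other.
\end{prop}
\begin{proof}
Consider the observable $D=D_{e_2,e_3^*}$ in the variables $(a,n)$, and the observables $D^u=D_{e_3+ue_1,e_2^*}$ in the variables $(b,m)$. The element $e_{13}(u)$ fixes $D$ and takes $D^0$ to $D^u$.

The formula $U\times U'\mapsto\|D(U)D^u(U')\|_2^2$ defines an $H$-invariant measure on the opposite pairs in $\mathcal Y\times\mathcal Y$, independent of $u$. It is locally finite by \eqref{eq:transport}, Lemma \ref{lem:count}(2) and Proposition \ref{prop:regular}. It is non-zero by Proposition \ref{prop:opposite}. By Proposition \ref{prop:pairing} it is carried by the single $H$-orbit
$$\mathcal O=\{|\langle a,m\rangle|=|\langle b,n\rangle|=1\}.$$
We obtain $H$-equivariant isometries
$$I_u:L^2(\mathcal O)\to\HH,\qquad I_u(f\otimes f')=D(f)D^u(f').$$
They satisfy $I_u=\alpha_{e_{13}(u)}I_0$. Put $K_u=I_u^*I_0$.

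The fibers of the map $(a,n,b,m)\mapsto(a,n,m)$ on $\mathcal O$ are the affine lines $b+\RR c$, where $c=\pm m\wedge n$. The contraction $K_u$ commutes with all functions of $(a,n,m)$ and with $H$. The stabilizer of a fiber acts on it by all translations and reflections. So $K_u$ acts on the fibers as convolution by an even distribution with bounded Fourier transform.

By the trace property,
$$\langle I_0(f_1\otimes f_1'),I_u(f_2\otimes f_2')\rangle=\Tr\big(D(f_1)\,D^0(f_1')D^u(\bar f_2')\,D(\bar f_2)\big).$$
We have $b\wedge(b+rc)=\pm rm$. By Proposition \ref{prop:cross}, the distribution is supported on $\{0,\pm r\}$, where $r=\kappa|u|^{\chi^*}$ and $\chi^*>0$ is the dual of $\chi$. Having a bounded Fourier transform, it is a measure $\theta_0\delta_0+\theta_1(\delta_r+\delta_{-r})$.

The element $\mathrm{diag}(t,t^{-1},1)\in G$ takes $I_u$ to $I_{tu}$ composed with a rescaling of $a$ and $m$ that does not depend on $u$. So the coefficients $\theta_i$ are the same for all $u>0$. Letting $u\to0$ gives $\theta_0+2\theta_1=1$. Letting $u\to\infty$ gives $\theta_0=0$ by the Howe--Moore theorem. Thus $K_u$ and $K_{-u}=K_u^*$ are both convolution by $\frac12(\delta_r+\delta_{-r})$.

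Let $f\in C_c(\mathcal O)$ be a unit vector with small support, so that the fibers meeting the support can be oriented. Let $f_1$ and $f_2$ be its translates by $r$ and by $2r$. For large $u$ we have $I_0f\perp I_0f_2$ and $I_uf_1\perp I_{-u}f_1$. The four remaining inner products among these unit vectors equal $\frac12$. Therefore
\begin{equation}\label{eq:four}
I_0f+I_0f_2=I_uf_1+I_{-u}f_1.
\end{equation}
Let $k\in C(\PP)$ be non-negative and vanish near the values of $[c]$ on $\supp f$. On $\supp f_1$ the point $[b]$ approaches $[c]$ as $u\to\infty$. So $(I_{\pm u}f_1)\,E_{e_3\pm ue_1}(k)=0$ for large $u$. Moreover $E_{e_3\pm ue_1}(k)\to E_{e_1}(k)$ strongly and $f_2\to0$ weakly. Pairing \eqref{eq:four} with $(I_0f)E_{e_1}(k)$ and letting $u\to\infty$ gives $(I_0f)E_{e_1}(k)=0$.

It follows that for every continuous $k$, right multiplication by $E_{e_1}(k)$ acts on the range of $I_0$ as multiplication by $k([c])$. Right multiplication by $E_{e_3}(k')$ acts there as multiplication by $k'([b])$. So their commutator annihilates this range from the right. The right support of the range is non-zero, and it is fixed by $H$ and by $\mathrm{diag}(t,t^{-1},1)$. It equals $1$ by ergodicity. Hence $E_{e_1}$ commutes with $E_{e_3}$, and we conclude by $2$-transitivity.
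\end{proof}

\begin{cor}\label{cor:frame}
There is a sharp covariant observable $F$ on $H$ whose image under $x\mapsto xp$ is $E_p$ for all $p\in\PP$. It satisfies $\alpha_gF(A)=F(Ag^{-1})$, and $W^v_s$ is a scalar multiple of $F(|xv|^{is})$.
\end{cor}
\begin{proof}
Regard the $E_p$ as random points on one measure space. By ergodicity the event that two given ones coincide, or that three given ones are collinear, is null or conull. So distinct points go to distinct points almost surely, by Corollary \ref{cor:span}. The observable of the line $pp'$ is then the join of $E_p$ and $E_{p'}$. By Proposition \ref{prop:incident} and Corollary \ref{cor:incidence}(3), both collinearity and non-collinearity are preserved almost surely.

Let $x\in H=\mathrm{PGL}_3(\RR)$ be the random element with $E_p=xp$ for the four points of the standard projective frame. This equality extends to rational points by joins and intersections, and to all points by continuity. The element $x$ defines $F$, and both transformation rules follow from its uniqueness. Finally $F(|xe_1|^{is})$ is $V$-invariant of weight $s$.
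\end{proof}

\subsection*{Two targets}
Let $\sigma_1,\sigma_2$ be as in Theorem \ref{thm:cocycle}, each normalized as in \S\ref{sec:singular}. Form the algebra $\M$ of \S\ref{sec:induced} for the homomorphism $(\sigma_1,\sigma_2)$ into $H\times H$. It contains the algebras of $\sigma_1$ and of $\sigma_2$, and their two copies of $L^\infty(H)$ commute. We distinguish them by superscripts.

\begin{prop}\label{prop:two}
The observables $F^1$ and $F^2$ commute.
\end{prop}
\begin{proof}
Let $p=[e_1]$. Taking limits along $d_t$ shows that $E^1_p$ commutes with $D^2_{e_1}$. Proposition \ref{prop:regular} shows that it commutes with $E_\ell^2$ for every line $\ell$ through $p$. So $E^1_p$ commutes with $F^2(L^\infty(H/V'))$, where $V'=V\rtimes\langle\mathrm{diag}(1,-1,-1)\rangle$ is the common stabilizer of $\pm e_1$ and of these lines.

The map $I(f_1\otimes f_2)=F^1(f_1)F^2(f_2)$ is an equivariant isometry from $L^2(H\times H)$ to $L^2(\M)$. For a bounded Borel function $k$ on $\PP$, let $k(x^{-1}y)$ act on $L^2(\M)$ via $F^1$ on the left and $E_p^1$ on the right. Its compression by $I$ commutes with left translations, with functions of the first variable, and with $L^\infty(H/V')$ in the second variable. By the commutation theorem of \cite{takesaki69} it equals $1\otimes\Pi(k)$ with $\Pi(k)\in\rho(V')''$. Applying $\alpha_u$ gives
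$$\Pi(uU)=\rho(u)\Pi(U)\rho(u)^*\quad\forall u\in V.$$

Let $\mathbb E$ be the conditional expectation of $\rho(V')''$ onto the abelian algebra $\rho(V)''$. Since $[V':V]=2$ we get
$$\Pi(U)\le2\,\mathbb E\,\Pi(U)=2\,\mathbb E\,\Pi(uU)\quad\forall u\in V.$$
Every point other than $p$ has a neighborhood $U$ with infinitely many disjoint $V$-translates, and then $\Pi(U)=0$. So $y=xp$ on the range of $I$. This means that
$$F^1(f_1)F^2(f_2)E^1_p(k)=F^1(f_1)E^1_p(k)F^2(f_2).$$
Hence $F^2$ commutes with $E_p^1$, and therefore with all of its $G$-translates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cocycle}]
For $f\in C_0(H)$ the orbit map of $F(f)$ under $G\times H$ is norm continuous. So $F(f)$ is a norm continuous function $G\times H\to\M_0$. Let $F_\sigma(f)$ be its value at $(e,e)$. This defines a $*$-homomorphism satisfying
$$F(f)(g,h)=F_\sigma\big(f(h\,\cdot\,g^{-1})\big).$$
It is non-degenerate because $F$ is. The definition of $\M$ gives the required equivariance with $\iota$ the identity. If $\sigma$ was replaced by its inverse transpose, we push $F_\sigma$ forward by that automorphism. The last assertion follows from Proposition \ref{prop:two}.
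\end{proof}

\section{Rigidity of universal lattices}\label{sec:rigidity}

Let $\Gamma,\Lambda$ and $\theta$ be as in Theorem \ref{thm:main}. The subgroup $\Gamma_0=\Gamma\cap\SL3\ZZ$ has finite index in $\SL3\ZZ$ \cite{tits}. By Zariski density, it acts on $\Gamma\setminus\{e\}$ by conjugation with infinite orbits. For the same reason $\Gamma$ has trivial amenable radical, so $\Cr(\Gamma)$ has a unique trace \cite{BKKO}. Thus $\theta$ preserves the canonical traces. We use it to identify
$$\Cr(\Gamma)=\Cr(\Lambda)\quad\text{and}\quad M=L\Gamma=L\Lambda.$$

\subsection*{The comultiplication}
Let $\Delta_n:M\to M^{\vt n}$ be the embedding given by $\Delta_n(v_\lambda)=v_\lambda^{\otimes n}$, and write $\Delta=\Delta_2$. It maps $\Cr(\Gamma)$ into its minimal tensor power. So $\gamma\mapsto\Delta_n(u_\gamma)$ is a noncommutative cocycle on $\Gamma_0$ with $Q=M$ and $\Sigma=\Gamma^{n-1}$.

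\begin{lemma}\label{lem:ergodic}
$\Delta_n(L\Gamma_0)'\cap M^{\vt n}=\CC$.
\end{lemma}
\begin{proof}
Let $\lambda\in\Lambda\setminus\{e\}$ have centralizer $C$. We claim that $L\Gamma_0$ does not intertwine into $LC$ in the sense of Popa \cite[\S2]{popa}. Otherwise there are a unital embedding $\psi:L\Gamma_0\to q\mathrm M_l(LC)q$ and a non-zero partial isometry $v\in\mathrm M_{1,l}(M)q$ with $xv=v\psi(x)$. Since $L\Gamma_0'\cap M=\CC$, the projection $v^*v$ is minimal in the finite von Neumann algebra $\psi(L\Gamma_0)'\cap q\mathrm M_l(M)q$. So this algebra has a finite dimensional summand. It also contains $v_\lambda q$. Thus $v_\lambda$ has an eigenvector and $\lambda$ has finite order. By assumption $C$ has the Haagerup property. This is impossible because $\Gamma_0$ is an infinite Kazhdan group \cite{CJ}.

By \cite[proof of Theorem 4.3]{IPP} there are now elements $\gamma_j\in\Gamma_0$ such that the $\Lambda$-Fourier mass of $u_{\gamma_j}$ on each coset of each such centralizer tends to $0$. Let $t,t'\in\Lambda^n$ with $t$ off the diagonal. The elements $\lambda\in\Lambda$ with $\lambda t\in t'\Lambda$ lie in one such coset, where $\Lambda$ is embedded diagonally. So
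$$\langle\Delta_n(u_{\gamma_j})v_t\Delta_n(u_{\gamma_j})^*,v_{t'}\rangle\to0.$$
The relative commutant is therefore contained in $\Delta_n(M)$, and equals $\Delta_n(L\Gamma_0'\cap M)=\CC$.
\end{proof}

For $n=2$ the law of the cocycle is $\nu_\gamma(s)=\sum_\lambda|\tau(u_\gamma v_\lambda^*)|^2|\tau(v_\lambda u_s^*)|^2$. By dominated convergence,
\begin{equation}\label{eq:proper}
\nu_\gamma(s)\to0\quad\text{as }\gamma\to\infty,\text{ for each }s\in\Gamma.
\end{equation}

\subsection*{Real points}
A single evaluation map need not be discrete, but a large set of them is discrete in the following sense.

\begin{lemma}\label{lem:remez}
There is a cube $B\subset\RR^k$, with normalized Lebesgue measure $|\cdot|$, such that for every $C>0$ the set
$$\Gamma_C=\big\{s\in\Gamma\;:\;|\{z\in B:\|s(z)\|\le C\}|\ge\tfrac1{10}\big\}$$
is finite.
\end{lemma}
\begin{proof}
The case $k=0$ is clear. Otherwise let $B=[-T,T]^k$ with $T>80k$. Let $f\in\R$ be non-zero of degree $n$, with $|f|\le C$ on a tenth of $B$. The Remez inequality of Brudnyi and Ganzburg \cite{BG} gives $\sup_B|f|\le(40k)^nC$. Some coefficient of $f$ of degree $n$ has modulus at least $1$. Expanding $f$ in products of Chebyshev polynomials gives $\sup_B|f|\ge(T/2)^n$. So $n$ is bounded, and then so is $\sup_B|f|$. Only finitely many $f$ qualify.
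\end{proof}

Let $\sigma_z:\Gamma\to H$ be evaluation at $z$. Let $Z\subset B$ be the set of $z$ for which $(\sigma_{z*}\nu_\gamma)$ is not tight. For $z\in Z$ Theorem \ref{thm:cocycle} provides a projection-valued measure $F_z$. Together these generate an abelian von Neumann algebra $\mathcal A\subset M\vt\BB(L^2M)$, globally invariant under $\Gamma_0\times\Gamma$. We write $\omega_\xi$ for the vector state of $\xi\in L^2M$.

\begin{prop}\label{prop:wandering}
There is a non-zero projection $e\in\mathcal A$ such that $\sum_{s\in\Gamma}s\cdot e$ is bounded.
\end{prop}
\begin{proof}
Let $Y_C$ be the closed set of $z\in B$ such that $\nu_\gamma\{s:\|s(z)\|\le C\}\ge\frac12$ for all $\gamma\in\Gamma_0$. Fubini's theorem gives $\frac12|Y_C|\le\frac1{10}+\nu_\gamma(\Gamma_C)$. So $|Y_C|\le\frac15$ by \eqref{eq:proper}. The sets $Y_C$ increase with $C$ and cover $B\setminus Z$. Thus $Z$ contains a set of measure $\frac45$.

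Let $\Omega=\{x\in H:\|x^{\pm1}\|\le C\}$. For $C$ large enough the set
$$Z'=\{z\in Z:(\tau\otimes\omega_1)(F_z(\Omega))\ge\tfrac9{10}\}$$
has outer measure at least $\frac12$. Choose finitely supported probability measures $m_j$ on $Z'$ converging to the normalized Lebesgue measure on its closure. Let $a\in\mathcal A$ be a weak limit point of $\int F_z(\Omega)\,dm_j(z)$.

The sets $\Omega$ and $s(z)\Omega$ are disjoint unless $\|s(z)\|\le C^2$. So for $s\notin\Gamma_{C^2}$ we have
$$a+s\cdot a\le1+\limsup_jm_j\{z:\|s(z)\|\le C^2\}\le\tfrac65.$$
The spectral projection $e=1_{(3/5,1]}(a)$ is non-zero by the choice of $Z'$. As $\mathcal A$ is abelian, $e$ is orthogonal to $s\cdot e$ for all $s$ outside the finite set $\Gamma_{C^2}$.
\end{proof}

\subsection*{Recovering the group}

\begin{prop}\label{prop:lattice}
There is a unitary $w\in M$ with $u_\gamma\in\TT\,wv_\Lambda w^*$ for all $\gamma\in\Gamma_0$.
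\end{prop}
\begin{proof}
Consider the two normal embeddings of $M\vt\BB(L^2M)$ given by
$$j_1(v_\lambda\otimes T)=v_\lambda\otimes T\otimes v_\lambda\quad\text{and}\quad j_2(v_\lambda\otimes T)=v_\lambda\otimes v_\lambda\otimes T.$$
The map $j_i$ takes $\Delta$ to $\Delta_3$. It identifies $\ell^\infty(\Gamma)$ and the right $\Gamma$-action with those of the $i$-th coordinate of $\Gamma^2$, and its image is fixed by the other coordinate. So it induces an equivariant embedding of the algebras of \S\ref{sec:induced} that preserves each $P_g$. The observables $E_p$ and $F$ were obtained from strong limits of the $P_g$. Hence $j_i\circ F_z$ is the measure attached to the cocycle $\Delta_3$ and to the homomorphism $\sigma_z\circ\mathrm{pr}_i$. By Theorem \ref{thm:cocycle} the algebras $j_1(\mathcal A)$ and $j_2(\mathcal A)$ commute.

Let $U$ be the unitary of $L^2M\otimes L^2M$ given by $v_\lambda\otimes\xi\mapsto v_\lambda\otimes v_\lambda^*\xi$. Let $r_\lambda$ be right multiplication by $v_\lambda^*$. Then $U$ commutes with the right $\Gamma$-action on the second leg, and
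$$U\Delta(x)U^*=x\otimes1,\qquad U(r_\lambda\otimes1)U^*=r_\lambda\otimes v_\lambda.$$
So $\mathcal B=U\mathcal AU^*$ is normalized by $u_\gamma\otimes1$ for $\gamma\in\Gamma_0$, and it commutes with $r_\lambda\otimes v_\lambda$. The analogous unitary on three legs conjugates $j_1(\mathcal A)$ and $j_2(\mathcal A)$ to the copies of $\mathcal B$ on the legs $1,2$ and $1,3$. As these commute, the slices $(\mathrm{id}\otimes\omega_\xi)(\mathcal B)$ generate an \emph{abelian} von Neumann algebra $\mathcal E\subset\BB(L^2M)$. It is normalized by $u_{\Gamma_0}$ and by $r_\Lambda$.

Let $e$ be as in Proposition \ref{prop:wandering}. Put $e'=UeU^*$ and $b=(\mathrm{id}\otimes\omega_1)(e')\in\mathcal E$. Computing the partial trace of $e'$ in the two bases $(v_\lambda)$ and $(u_s)$ gives
$$\sum_{\lambda\in\Lambda}r_\lambda br_\lambda^*=(\mathrm{id}\otimes\Tr)(e')=(\mathrm{id}\otimes\omega_1)\Big(\sum_{s\in\Gamma}s\cdot e'\Big).$$
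The right side is bounded and non-zero. Applying $\omega_1$ shows that $b$ is a non-zero trace class operator. So $\mathcal E$ has a minimal projection $f$ of finite rank.

The group $\Gamma_0\times\Lambda$ permutes the minimal projections of $\mathcal E$. The sum of the $\Lambda$-orbit of $f$ is a projection in $M$. Its $\Gamma_0$-conjugates are equal or orthogonal, so there are finitely many of them. Finite index subgroups of $\Gamma_0$ have trivial commutant in $M$, so this projection is $1$. Hence the range $\mathcal V$ of $f$ has the property that for each $\gamma\in\Gamma_0$ there is some $\lambda\in\Lambda$ with $u_\gamma\mathcal V=\mathcal Vv_\lambda$.

The span of $\mathcal V\mathcal V^*$ in $L^1(M)$ is then finite dimensional and invariant under conjugation by $\Gamma_0$. The $\Gamma$-Fourier coefficients of its elements vanish at infinity, so it consists of scalars. It follows that $\mathcal V=\CC w$ for a unitary $w$.
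\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Replace $v_\lambda$ by $wv_\lambda w^*$ and redefine $\Delta$ accordingly. The subgroup
$$\Gamma_1=\{\gamma\in\Gamma:u_\gamma\in\TT v_\Lambda\}$$
now contains $\Gamma_0$. We need to show that $\Gamma_1=\Gamma$. Let $\Gamma$ act on $M\vt M$ by conjugation with $u_\gamma\otimes u_\gamma$, and put $c_\gamma=\Delta(u_\gamma)(u_\gamma\otimes u_\gamma)^*$. Then
$$c_{\gamma\gamma'}=c_\gamma\,(\gamma\cdot c_{\gamma'}).$$
If $\gamma\in\Gamma_1$ then $c_\gamma$ is a scalar, so $c_{\gamma\gamma'\gamma^{-1}}=\gamma\cdot c_{\gamma'}$. Conversely, if the Fourier support of $c_\gamma$ in $\Gamma^2$ is a single point then $\Delta(u_\gamma)$ is an elementary tensor, and this forces $\gamma\in\Gamma_1$.

Let $\gamma=e_{12}(r)$ with $r\in m\R$. It commutes with the elements $e_{13}(m)$ and $e_{32}(m)$ of $\Gamma_0$. The elements of $\SL3\R$ with a finite orbit under conjugation by the group these generate are those of $e_{12}(\R)$. So $c_\gamma$ is supported on $e_{12}(\R)^2$. Likewise $c_{\gamma'}$ is supported on $e_{13}(\R)^2$ for $\gamma'=e_{13}(mr)$. We have $\gamma\gamma'=g\gamma g^{-1}$ with $g=e_{23}(-m)\in\Gamma_0$, and therefore
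$$c_\gamma c_{\gamma'}=g\cdot c_\gamma.$$
The support of the left side is the Cartesian product of the two supports. On the support of the right side, the $e_{13}$-coordinates are $m$ times the $e_{12}$-coordinates. So the support of $c_\gamma$ is a single point.

By symmetry $\Gamma_1$ contains every $e_{ij}(m\R)$. By a lemma of Tits \cite{tits}, reproduced in \cite[\S5]{LL}, it then contains the normal closure $\EL3{m^2\R}$ of the groups $e_{ij}(m^2\R)$ in $\SL3\R$. Let $\gamma\in\Gamma$ and $g\in\EL3{m^2\R}$. The relation $g\gamma=\gamma(\gamma^{-1}g\gamma)$ shows that $g\cdot c_\gamma$ is a scalar multiple of $c_\gamma$. The Zariski dense group $\EL3{m^2\R}$ has infinite orbits on $\Gamma^2\setminus\{e\}$. So $c_\gamma$ is a scalar, and $\Gamma_1=\Gamma$.

Write $u_\gamma=\omega(\gamma)v_{\delta(\gamma)}$. Then $\omega$ and $\delta$ are homomorphisms. The map $\delta$ is bijective because both $(u_\gamma)$ and $(v_\lambda)$ are orthonormal bases of $L^2M$.
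\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
A non-trivial torsion element of $\SL3\R$ is semisimple and not scalar. Its centralizer embeds in $\mathrm{GL}_2$ of a field, so it has the Haagerup property \cite{GHW}. Thus Theorem \ref{thm:main} applies to any two universal lattices. These groups are perfect, so $\omega$ is trivial. By the normal subgroup structure theorem, see \cite[\S5]{LL}, the normal subgroups of $\SL3\R$ with quotient $\SL3{\mathbb F_2}$ correspond to the ring homomorphisms $\R\to\mathbb F_2$. There are $2^k$ of these, so the group determines $k$.
\end{proof}

\begin{thebibliography}{BKKO17}

\bibitem[Bek07]{bekka} B. Bekka, \emph{Operator-algebraic superrigidity for $SL_n(\mathbb Z)$, $n\ge3$}, Invent. Math. 169 (2007).

\bibitem[BG73]{BG} Yu. Brudnyi and M. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR-Izv. 7 (1973).

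\bibitem[BIP21]{BIP} R. Boutonnet, A. Ioana and J. Peterson, \emph{Properly proximal groups and their von Neumann algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

\bibitem[BKKO17]{BKKO} E. Breuillard, M. Kalantar, M. Kennedy and N. Ozawa, \emph{$C^*$-simplicity and the unique trace property for discrete groups}, Publ. Math. IH\'ES 126 (2017).

\bibitem[CHS26]{CHS} J. Curda, S. Hua and R. Slutsky, \emph{$C^*$-algebras constructed using acyclic groups}, arXiv:2611.21817.

\bibitem[CI18]{CI} I. Chifan and A. Ioana, \emph{Amalgamated free product rigidity for group von Neumann algebras}, Adv. Math. 329 (2018).

\bibitem[CIOS23]{CIOS} I. Chifan, A. Ioana, D. Osin and B. Sun, \emph{Wreath-like products of groups and their von Neumann algebras I: $W^*$-superrigidity}, Ann. of Math. 198 (2023).

\bibitem[CJ85]{CJ} A. Connes and V. Jones, \emph{Property T for von Neumann algebras}, Bull. London Math. Soc. 17 (1985).

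\bibitem[ER18]{ER} C. Eckhardt and S. Raum, \emph{$C^*$-superrigidity of 2-step nilpotent groups}, Adv. Math. 338 (2018).

\bibitem[Fur99]{furman} A. Furman, \emph{Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. 150 (1999).

\bibitem[GHW05]{GHW} E. Guentner, N. Higson and S. Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. IH\'ES 101 (2005).

\bibitem[HT92]{HT} R. Howe and E.-C. Tan, \emph{Non-abelian harmonic analysis}, Springer, 1992.

\bibitem[IPP08]{IPP} A. Ioana, J. Peterson and S. Popa, \emph{Amalgamated free products of weakly rigid factors and calculation of their symmetry groups}, Acta Math. 200 (2008).

\bibitem[IPR24]{IPR} I. Ishan, J. Peterson and L. Ruth, \emph{Von Neumann equivalence and properly proximal groups}, Adv. Math. 438 (2024).

\bibitem[IPV13]{IPV} A. Ioana, S. Popa and S. Vaes, \emph{A class of superrigid group von Neumann algebras}, Ann. of Math. 178 (2013).

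\bibitem[LL23]{LL} O. Lavi and A. Levit, \emph{Characters of the group $\mathrm{EL}_d(R)$ for a commutative Noetherian ring $R$}, Adv. Math. 419 (2023).

\bibitem[OAI26a]{OAI1} OpenAI, \emph{Arithmeticity of twisted finite correspondences for lattices over local fields}, preprint (2026), github.com/openai/math.

\bibitem[OAI26b]{OAI2} OpenAI, \emph{The arithmetic category and stable recovery of lattice factors}, preprint (2026), github.com/openai/math.

\bibitem[Oza04]{ozawa} N. Ozawa, \emph{Solid von Neumann algebras}, Acta Math. 192 (2004).

\bibitem[Pop06]{popa} S. Popa, \emph{Strong rigidity of $\mathrm{II}_1$ factors arising from malleable actions of $w$-rigid groups, I}, Invent. Math. 165 (2006).

\bibitem[Sch20]{schmidt} S. Schmidt, \emph{On the quantum symmetry of distance-transitive graphs}, Adv. Math. 368 (2020).

\bibitem[Sus77]{suslin} A. Suslin, \emph{On the structure of the special linear group over polynomial rings}, Math. USSR-Izv. 11 (1977).

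\bibitem[Tak69]{takesaki69} M. Takesaki, \emph{A generalized commutation relation for the regular representation}, Bull. Soc. Math. France 97 (1969).

\bibitem[Tak03]{takesaki} M. Takesaki, \emph{Theory of operator algebras II}, Springer, 2003.

\bibitem[Tit76]{tits} J. Tits, \emph{Syst\`emes g\'en\'erateurs de groupes de congruence}, C. R. Acad. Sci. Paris S\'er. A 283 (1976).

\bibitem[Zho26]{zhou} S. Zhou, \emph{ICC property (T) groups without $W^*$-superrigidity}, arXiv:2608.02327.

\bibitem[Zim84]{zimmer} R. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
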